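# The 10/13 law for diffusion in random cellular flows

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1989 Isichenko, Kalda and their coauthors predicted that a steady random incompressible planar flow of amplitude $A$ enhances diffusion by a factor $A^{10/13}$. For a periodic cellular flow the factor is $A^{1/2}$. We prove the prediction, up to multiplicative constants, for a smooth flow with triangular cells and independent random saddle heights. The estimate is uniform in the strength of the disorder. We also show that in a domain of size $L$ this flow passes from homogenization to averaging at $A\approx L^{13/5}$, rather than at the periodic threshold $A\approx L^4$. For square cells we determine the effective diffusivity, up to constants, in terms of critical arm probabilities.

## 1. Introduction

Let $\psi$ be a bounded stationary stream function on $\mathbb R^2$. Write $\nabla^\perp=(-\partial_2,\partial_1)$, $b=\nabla^\perp\psi$, and
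$$\mathcal Lu=-\Delta u+A\,b\cdot\nabla u=-\nabla\cdot(\nabla u+A\psi\nabla^\perp u).$$
Fix a unit vector $\xi$. There is a solution of $\mathcal Lu=0$ whose gradient is stationary and square integrable with mean $\xi$, and this gradient is unique [JKO]. The *effective diffusivity* in direction $\xi$ is
$$\sigma(A)=\langle|\nabla u|^2\rangle .$$
Here stationarity refers to a lattice of translations, and $\langle\cdot\rangle$ is the expected average over a period. All our estimates are uniform in $\xi$.

### Previous results

For periodic cellular flows, $\sigma(A)\asymp A^{1/2}$ [FP94, Ko]. Iyer, Komorowski, Novikov and Ryzhik [IKNR] showed that in a domain of size $L$ such a flow passes from homogenization to averaging at $A\approx L^4$. The periodic transition was later described exactly [HKP, HIKNP]. The authors of [IKNR] conjectured that for other flows, too, the transition occurs when $\sigma(A)/L^2$ is comparable to the strong-flow eigenvalue.

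These results rely on all saddles of $\psi$ lying at one level. Disorder destroys this property, and the long streamlines become fractal percolation interfaces. For that situation the law $\sigma(A)\approx A^{10/13}$ was predicted in [IKTTY]; see also [GIK, Is]. Equivalently, with velocity of order one and molecular diffusivity $\kappa$, the effective diffusivity should be $\kappa^{3/13}$.

The closest mathematical work is that of Fannjiang and Papanicolaou [FP97]. They derived the law from variational principles, for general random flows and for randomized cellular flows. They took as input properties of percolation and values of exponents that had not been proved. I know of no earlier unconditional proof of the law for any flow.

### The model

Let $a_1,a_2,a_3$ be unit vectors with sum zero. Let $\psi_0$ be one of
$$\sin(\pi x_1)\sin(\pi x_2)\quad\text{(square cells)},\qquad \prod_{j=1}^3\sin(\pi a_j\cdot x)\quad\text{(triangular cells)}.$$
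The zero set of $\psi_0$ is a square or triangular grid, and we refer to its vertices, edges and cells. Fix a smooth function $0\le\varphi\le1$ that equals $1$ on $B(0,1/10)$ and is supported in $B(0,1/5)$. Let $\omega_z$, indexed by the vertices, be independent and uniform on $[-1,1]$. Set
$$\psi(x)=\psi_0(x)+\delta\sum_z\omega_z\,\varphi(x-z),\qquad 0\le\delta\le\delta_0,$$
where $\delta_0>0$ is a small constant fixed in Section 2.

### Results

**Theorem 1 (the 10/13 law).** *For triangular cells, uniformly in $A\ge1$ and $0\le\delta\le\delta_0$,*
$$\sigma(A)\asymp A^{1/2}+\delta^{7/13}A^{10/13}.$$

This follows from a scaling relation that holds for both grids. Let $\pi_j(r,R)$, $j=2,4$, be the critical probability of $j$ alternating arms across an annulus with radii $r$ and $R$. We use bond percolation on $\mathbb Z^2$ for square cells, and site percolation on the triangular lattice for triangular cells. Put $\pi_j(R)=\pi_j(r_0,R)$ for a fixed large $r_0$, with $\pi_j(R)=1$ for $R\le r_0$.

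**Theorem 2 (scaling relation).** *Let $n_A$ be the least integer $n\ge1$ with $n^6\pi_2(n)\pi_4(n)^2\ge\delta^2A$. For both grids, uniformly in $A\ge1$ and $0\le\delta\le\delta_0$,*
$$\sigma(A)^2\asymp A\,n_A^2\,\pi_2(n_A).$$
*In particular, for square cells $c\,\delta^{1/2}A^{3/4}\le\sigma(A)\le CA^{1-c}$.*

Thus arbitrarily weak disorder changes the exponent $1/2$ for the flow studied in [IKNR]. Theorem 2 gives $\sigma(A)=A^{10/13+o(1)}$, for fixed $\delta>0$, whenever
$$\pi_2(n)=n^{-1/4+o(1)},\qquad \pi_4(n)=n^{-5/4+o(1)}.\tag{E}$$
For the triangular lattice, (E) is a theorem of Smirnov and Werner [SW]. For the square lattice, the underlying convergence to $\mathrm{SLE}_6$ has recently been announced [OA]. We do not use that announcement.

Let $\lambda$ be the principal Dirichlet eigenvalue of $\mathcal L$ in $D_L=(-L/2,L/2)^2$. Let $\tau$ be the mean exit time, so that $\mathcal L\tau=1$ in $D_L$ and $\tau=0$ on $\partial D_L$.

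**Theorem 3 (from homogenization to averaging).** *Fix $0<\delta\le\delta_0$. Take triangular cells, or take square cells and assume (E). There are $c,C>0$ such that, for every $\varepsilon>0$,*
$$c\Big(1+\frac{L^2}{\sigma(A)}\Big)\le\frac1\lambda\le\max_{D_L}\tau\le L^\varepsilon+C\frac{L^2}{\sigma(A)}$$
*with a probability that tends to $1$ as $L\to\infty$, uniformly in $A\ge1$.*

For triangular cells this gives $\lambda\asymp A^{10/13}/L^2$ when $A\le L^{13/5-\varepsilon}$, and $\lambda=L^{o(1)}$ when $A\ge L^{13/5}$. So the conjecture of [IKNR] holds for this flow, up to factors $L^{o(1)}$.

I do not prove that $\sigma(A)/A^{10/13}$ converges, and I do not treat Gaussian stream functions.

### The method

The physical argument runs as follows. Transport takes place in a band $\{|\psi|<h\}$. Streamlines in this band have diameter up to $n\approx(\delta/h)^{4/3}$ and length up to $\ell\approx n^{7/4}$. Equating the time $h^2$ to diffuse across the band with the travel time $\ell/A$ determines $h$, and then $\sigma\approx Ah\approx\ell/h$.

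The difficulty is that the band branches at every scale, so it has no usable boundary-layer coordinates. We therefore construct no test functions. We prove instead a length–area inequality for solutions, using a heat balance on contours made of streamlines and level curves of the solution (Section 3). Applied to the corrector, this inequality bounds $\sigma$ from below. Applied to the conjugate function, in the spirit of Keller–Dykhne duality, it bounds $\sigma$ from above. The main probabilistic step shows that the band has no short cuts (Section 4).

Constants $c,C$ may change from line to line. They do not depend on $A$, and before Section 6 they do not depend on $\delta$. Balls are closed.

## 2. Level sets and percolation

Fix a small $h_0>0$ and put $\delta_0=h_0/4$. Let $|t|\le h_0$. Outside the discs $B(z,1/10)$, zero is a regular value of $\psi_0$, so there $\{\psi=t\}$ consists of one arc close to each edge. Inside $B(z,1/10)$ it is the set $\{\psi_0=t-\psi(z)\}$, where $\psi(z)=\delta\omega_z$. This gives the following description when $t$ differs from every $\psi(z)$.

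Colour the cells where $\psi_0>0$ black and the other cells white. *At level $t$*, colour a vertex $z$ black if $\psi(z)>t$, and white otherwise. Form *clusters* by joining cells through vertices of their own colour. The components of $\{\psi>t\}$ and $\{\psi<t\}$ correspond to the black and white clusters, up to bounded Hausdorff distance.

The level curves follow the *interfaces* between clusters, with bounded length per edge. Interfaces are paths of edges, oriented by the flow, and every edge lies on exactly one. We round their corners so that they are simple and disjoint. The colouring is bond percolation on a square lattice, or site percolation on the triangular lattice. For $|t|\le\delta$ its parameter is $\frac12-\frac t{2\delta}$.

**Gates.** Let $0<h\le h_0$ and let $e$ be an edge. Through each point of $e$ within distance $1/10$ of its midpoint, take the short perpendicular segment along which $\psi=\psi_0$ increases from $-h$ to $h$. These segments are *transversals*, and their union is the *gate* of $e$. Transversals have length at most $Ch\le1$, and distinct gates are disjoint.

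A path *uses* a gate if it meets every transversal of that gate. The *type* of a gate is the pair of components of $\{\psi\ge h\}$ and $\{\psi\le-h\}$ that contain the ends of its transversals.

**Near-critical estimates.** Put
$$\ell_n=n^2\pi_2(n),\qquad h_n=\frac{\delta}{n^2\pi_4(n)}.$$
Call a product measure on colourings *$n$-critical* if all its parameters are within $1/(n^2\pi_4(n))$ of $1/2$. The parameters may vary from vertex to vertex. In particular, colouring each vertex at some fixed level in $[-h_n,h_n]$ gives an $n$-critical measure.

We use the following standard results of Kesten's theory; see [Ke] and [No, §§3–8]. They incorporate Kesten's relation, which says that the correlation length at level $h_n$ is comparable to $n$. All bounds are uniform over large $n$ and over $n$-critical measures.

**(P1)** The Russo–Seymour–Welsh bounds hold for both colours at scales up to $n$. By the BK inequality, the number of disjoint crossings of an annulus of fixed shape at these scales has an exponential tail.

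**(P2)** For $j=2,4$ and $r_0\le r\le R\le n$, the probability of $j$ alternating arms is comparable to $\pi_j(r,R)$. This remains true if the arms must land on prescribed separated arcs and continue along disjoint corridors of fixed shape at scale $R$. Moreover,
$$\pi_j(r,R)\asymp\pi_j(r,s)\,\pi_j(s,R)\quad(r\le s\le R),\qquad \pi_2(r,R)\ge c\,\frac rR,\qquad \pi_4(r,R)\ge c\Big(\frac rR\Big)^{2-c}.$$

**(P3)** At level $h_n/2$, a black cluster joins $B(x,n)$ to $\partial B(x,Kn)$ with probability at most $Ce^{-cK}$. The same holds for white clusters at level $-h_n/2$.

It follows from (P2) that
$$\sum_{k\le r}k\,\pi_j(k)\le Cr^2\pi_j(r),\qquad \frac{r^2\pi_4(r)}{n^2\pi_4(n)}\le C\Big(\frac rn\Big)^c\quad(r\le n).\tag{2.1}$$

## 3. A length–area inequality

This section is deterministic, and $A$ may have either sign. Fix $h$ and $\ell>0$, and suppose that some of the gates have been declared *strong*. Write $B_R=B(x,R)$.

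**Definition.** Let $R\ge100$ and let $N\ge1$ be an integer. The ball $B_R$ is *$N$-good* if the following hold.

- **(G1)** Every component of $\{|\psi|>h/2\}$ that meets $B_{3R}$ has diameter at most $R/10$.
- **(G2)** Every path in $\{|\psi|<h\}\cap B_{2R}$ of diameter at least $R/10$ uses at least $\ell/N$ distinct strong gates.
- **(G3)** The strong gates meeting $B_{2R}$ have at most $N$ types.
- **(G4)** Let $W_t$ be the union of the components of $\{\psi=t\}$ that pass through these gates. Then $\int_{h/2<|t|<h}\operatorname{length}(W_t)\,dt\le Nh\ell$.

For a smooth function $u$, let $S(u;x,R)$ be the set of regular values $\mu$ such that $\{u=\mu\}\cap B_R$ contains an arc of diameter at least $R/4$.

If $\mathcal Lu=0$ in a ball, its *conjugate* $v$ is defined there by
$$\nabla v=A\psi\nabla u-\nabla^\perp u.\tag{3.1}$$
The conjugate solves the elliptic equation $\nabla\cdot\big[(\nabla v-A\psi\nabla^\perp v)/(1+A^2\psi^2)\big]=0$. So both $u$ and $v$ obey the maximum principle.

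**Proposition 4.** *Put $q=\ell/h$. Suppose that $q\ge c_0$ and $|A|h\ge c_0q$, that $B_R$ is $N$-good, and that $u$ is smooth on $B_{4R}$. Then, with $C$ depending on $c_0$,*
$$|S(u;x,R)|\le CN^4\Big(q^{-1/2}\|\nabla u\|_{L^2(B_{4R})}+q^{-1}\|\mathcal Lu\|_{L^1(B_{4R})}\Big).\tag{3.2}$$
*If also $\mathcal Lu=0$ in $B_{4R}$ and $|A|h\le q/c_0$, then*
$$q^{1/2}\operatorname*{osc}_{B_{R/4}}u+q^{-1/2}\operatorname*{osc}_{B_{R/4}}v\le CN^5\|\nabla u\|_{L^2(B_{4R})}.\tag{3.3}$$

**Proof.** Write $D=\|\nabla u\|_{L^2(B_{4R})}$ and $F=\|\mathcal Lu\|_{L^1(B_{4R})}$. We may assume $D>0$.

*Step 1: choice of transversals and streamlines.* Fewer than $\ell/N$ gates in $B_{4R}$ satisfy $\int_{\rm gate}|\nabla u|^2>ND^2/\ell$. In every other strong gate meeting $B_{2R}$, use Fubini and Cauchy–Schwarz to choose a transversal $T$ with
$$\int_T|\nabla u|\le\alpha:=CN^{1/2}q^{-1/2}D.$$
Let $u_T$ be the value of $u$ at the midpoint of $T$. Index the types of the chosen transversals by $j$. There are at most $N$ of them.

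Let $t$ be a regular value of $\psi$ with $h/2<|t|<h$. By (G1), the level-$t$ curve through $T$ is a Jordan curve in $B_{3R}$ of diameter at most $R/10$. It crosses $T$ exactly once, so it separates the two components that form the type of $T$. It therefore crosses every transversal of that type. Thus this curve depends only on $t$ and the type $j$. Call it $\gamma_j(t)$.

By Cauchy–Schwarz, the coarea formula and (G4),
$$\int_{h/2<|t|<h}\int_{W_t}|\nabla u|\,ds\,dt\le C(Nh\ell)^{1/2}D.$$
Divide $(h/2,h)$ into $4N+2$ equal intervals and pick a suitable level in every second one. We obtain levels $t_1,\dots,t_{2N+1}$, separated by at least $h/(12N)$, such that all $\pm t_i$ are regular and
$$\int_{W_{t_i}\cup W_{-t_i}}|\nabla u|\le\beta:=CN^{3/2}q^{1/2}D.$$

*Step 2: barriers.* Let $Z_i$ be the union of all chosen transversals and all curves $\gamma_j(\pm t_i)$. We claim that every arc $\Gamma\subset B_R$ of diameter at least $R/4$ meets $Z_i$.

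Suppose not. By (G1), $\Gamma$ meets finitely many components of $\{|\psi|=t_i\}$, and each is a Jordan curve of diameter at most $R/10$. None of them meets a chosen transversal, since it would then be part of $Z_i$.

Take the outermost of these curves and push each slightly outward. This gives disjoint closed Jordan domains $U_k$ whose boundaries avoid $\{|\psi|=t_i\}$ and all chosen transversals. The set
$$\Gamma'=\Big(\Gamma\setminus\bigcup_kU_k\Big)\cup\bigcup_k\partial U_k\subset B_{2R}$$
is path connected. Its convex hull contains $\Gamma$, so its diameter is at least $R/4$. It avoids $\{|\psi|=t_i\}$, so by (G1) it lies in $\{|\psi|<t_i\}$. It also avoids the chosen transversals, so any path in it uses fewer than $\ell/N$ strong gates. This contradicts (G2).

*Step 3: heat balance.* Let $T$ be a chosen transversal of type $j$, and let $t\ne t'$ be two of the levels $\pm t_i$. Let $\Gamma\subset B_{3R}$ be a smooth simple arc that is disjoint from $T$ and meets both $\gamma_j(t)$ and $\gamma_j(t')$.

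Choose subarcs $T^0\subset T$ and $\Gamma^0\subset\Gamma$ that run from the first curve to the second and meet these curves only at their endpoints. Together with one arc of each curve, they bound a Jordan domain in $B_{3R}$.

For $\mu\in\mathbb R$, apply the divergence theorem on this domain to $\nabla u-A(u-\mu)b$, whose divergence is $-\mathcal Lu$. The flux element of $b$ along a curve is $\pm d\psi$, which vanishes on the two streamline arcs. Hence
$$|A|\,\Big|\int_{T^0}(u-\mu)\,d\psi-\int_{\Gamma^0}(u-\mu)\,d\psi\Big|\le\alpha+2\beta+F+\int_\Gamma|\nabla u|.\tag{3.4}$$
The first integral differs from $(t'-t)(u_T-\mu)$ by at most $|t'-t|\alpha$. Also $|A||t'-t|\ge cq/N$. Put
$$E=CN^{5/2}\big(q^{-1/2}D+q^{-1}F\big),$$
with $C$ large, so that $E\ge\alpha$. Then (3.4) has two consequences.

- (a) If $T,T'$ are chosen transversals of the same type, then $|u_T-u_{T'}|\le E$. To see this, take $\Gamma=T'$ and $\mu=u_{T'}$.
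- (b) If $\Gamma$ is as above, $u\equiv\mu$ on $\Gamma$, and $\int_\Gamma|\nabla u|\le q^{1/2}D$, then $|u_T-\mu|\le E$.

*Step 4: proof of (3.2).* By the coarea formula, the values $\mu$ with $\int_{\{u=\mu\}\cap B_R}|\nabla u|>q^{1/2}D$ form a set of measure at most $q^{-1/2}D$. Take any other $\mu\in S(u;x,R)$, and let $\Gamma$ be a corresponding arc.

If $\Gamma$ meets a chosen transversal $T$, then $|\mu-u_T|\le\alpha$. Otherwise Step 2 shows that for each of the $2N+1$ indices $i$, the arc meets some $\gamma_j(\pm t_i)$. Two indices must give the same type and the same sign, and then (b) applies.

In both cases (a) shows that $\mu$ lies within $2E$ of one of at most $N$ fixed numbers. Therefore $|S(u;x,R)|\le q^{-1/2}D+4NE$, which proves (3.2).

*Step 5: proof of (3.3).* By the maximum principle, $u$ and $v$ have no closed regular level curves in $B_{4R}$. So every regular value that $u$ takes in $B_{3R/4}$ belongs to $S(u;x,R)$. Sard's theorem and (3.2) give
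$$\operatorname*{osc}_{B_{3R/4}}u\le CN^4q^{-1/2}D.\tag{3.5}$$

Similarly, every regular value that $v$ takes in $B_{R/4}$ is taken along an arc from $B_{R/4}$ to $\partial B_{R/2}$. By Step 2, it is taken on $Z_1\cap B_{R/2}$.

The part of $Z_1$ belonging to one type consists of two curves and the transversals that join them. It has diameter at most $R/5+2$. So if it meets $B_{R/2}$, it lies in $B_{3R/4}$. By (3.1), the oscillation of $v$ is at most $(1+|A|h)\alpha$ on each of these transversals, and at most $\beta+|A|h\operatorname{osc}_{B_{3R/4}}u$ on each of the two curves. By (3.5), $v$ oscillates by at most $CN^4q^{1/2}D$ on this part of $Z_1$.

There are at most $N$ types, so the interval $v(B_{R/4})$ has length at most $CN^5q^{1/2}D$. ∎

## 4. Good balls are typical

For an edge $e$, let $B(e,s)$ be the ball centred at its midpoint. Let $\mathcal A(e,s)$ be the event that the clusters of both cells adjacent to $e$ leave $B(e,s)$. This event occurs whenever the interface through $e$ leaves $B(e,s)$.

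The next two lemmas adapt standard moment and exploration arguments.

**Lemma 5.** *Consider an $n$-critical measure and $1\le s\le n$. Let $Y$ count the edges $e$ in a given ball of radius $s$ for which $\mathcal A(e,s)$ occurs. Then $\mathbb EY^p\le C_p\ell_s^p$ for every integer $p\ge1$.*

**Proof.** Fix edges $e_1,\dots,e_p$. Put $d_1=s$ and $d_i=s\wedge\min_{j<i}|e_i-e_j|$. For each pairwise distance $d$, remove $[d/10,10d]$ from $[r_0,s]$. At most $p^2$ intervals remain.

For such an interval $(a,a')$, every pairwise distance is at most $a/10$ or at least $10a'$. So the edges split into well-separated groups. Around the edge of lowest index in each group, place the annulus with radii $a,a'$. All these annuli, over all intervals, are disjoint. On $\bigcap_i\mathcal A(e_i,s)$, each is crossed by two arms of opposite colours.

The edge $e_i$ receives an annulus for every remaining interval below $d_i$. These intervals cover $[r_0,d_i]$ apart from at most $p^2$ intervals of ratio $100$. Independence and (P2) give
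$$\mathbb P\Big(\bigcap_i\mathcal A(e_i,s)\Big)\le C_p\prod_i\pi_2(d_i).$$
Now sum over $e_p,e_{p-1},\dots,e_1$ in turn. By (2.1), each sum contributes at most $Cp\,\ell_s$. ∎

**Lemma 6.** *For $M\ge1$ and $\varepsilon>0$ there is $a>0$ with the following property. For any $n$-critical measure, any $y$ and any $1\le r\le n$, with probability at least $1-\varepsilon$, every piece of interface in $B(y,2Mr)$ of diameter at least $r$ has at least $a\ell_r$ edges.*

**Proof.** Such a piece crosses one of $O(M)$ fixed horizontal or vertical strips of width $r/4$. It suffices to treat one of them, say $\{0<x_1<r/4\}$. We shift all vertical lines below slightly, so that they contain no vertex.

Take an edge in the ball that crosses $\{x_1=0\}$. Explore its interface into the strip, revealing vertices as they are visited, and stop on leaving the strip. Explorations from different edges are disjoint until they reach $\{x_1=r/8\}$. By (P1), the expected number that reach this line is at most $C_M$.

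Let $k$ be a large integer and put $s=r/(160k)$. If $s$ is below a fixed constant, then $r\le Ck$ and the lemma is trivial. So assume that $s$ is large. Consider one exploration and the lines $x_1=r/8+20js$, $0\le j\le k$.

*Claim.* Condition on the exploration up to its first hit of one of these lines, with $j<k$. With conditional probability at least $c$, it cannot reach the next line without traversing $c\ell_s$ further edges.

To prove this, move the origin to the hitting point. The explored curve $\gamma$ is a crosscut of the part of the strip to the left of the origin. Suppose its black side is the upper one; the other case is symmetric. Then all revealed vertices above $\gamma$ are black, and all those below it are white. Resample the revealed vertices independently. The resulting colouring $\eta'$ has the original product law.

For an edge $e$ in $B((3s,0),s/2)$, let $F_e$ be the event that $\eta'$ contains the following two paths in $B(0,6s)$.

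- A black path starts in the black cell of $e$. It runs counterclockwise around the origin, in a corridor near radius $3s$, and ends on first meeting the negative $x_2$-axis.
- A white path starts in the white cell of $e$. It moves out to radius $5s$, runs clockwise in a corridor near that radius, and ends on first meeting the positive $x_2$-axis.

The corridors can be taken disjoint outside $B((3s,0),s)$. So $\mathbb P(F_e)\ge c\pi_2(s)$ by (P2). By Lemma 5 and the Paley–Zygmund inequality, with probability at least $c$ there are at least $c\ell_s$ edges for which $F_e$ occurs.

Suppose $F_e$ occurs. The black path enters the left part of the strip above $\gamma$ and ends below it, so it hits $\gamma$ from above. Before this hit it visits no revealed white vertex, so up to the hit it is black in the true colouring. In the same way, a truly white path joins the white cell of $e$ to the lower side of $\gamma$.

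If the exploration reaches the next line, it forms a crosscut of a wider strip, and these two paths cannot cross it. The two cells of $e$ then lie on opposite sides of this crosscut, so the crosscut contains $e$. This proves the claim.

By the claim, the expected number of explorations that cross the whole strip with fewer than $c\ell_s$ edges is at most $C_M(1-c)^k$. Choose $k$ large and note that $\ell_s\ge ck^{-2}\ell_r$. ∎

Now let $\delta>0$, and put
$$h=h_n,\qquad r=\theta n,\qquad \rho=r/10,$$
where $\theta\le1/10$ will be a small constant. Call an edge $e$, and its gate, *strong* if its black cluster at level $h$ and its white cluster at level $-h$ both leave $B(e,\rho)$.

**Lemma 7 (no short cuts).** *For every $\varepsilon>0$ there are $\theta,a'>0$ such that the following holds for all large $n$ and all $y$. With probability at least $1-\varepsilon$, every path in $\{|\psi|<h\}\cap B(y,5r)$ of diameter at least $4r$ uses at least $a'\ell_n$ strong gates.*

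**Proof.** Let $M\ge10$. Let $\eta^t$ be the colouring that uses level $t$ in $B(y,2Mr)$ and level $h$ outside. We first show that each of the following events can be given probability at least $1-\varepsilon/3$.

1. Some component of $\{\psi>h\}$ meets $B(y,Mr)$ and has diameter greater than $3r$.
2. At each of the levels $\pm h$, every piece of interface in $B(y,2Mr)$ of diameter at least $r$ has at least $a\ell_r/2$ strong edges.
3. No vertex $z\in B(y,2Mr)$ with $|\psi(z)|<h$ has four alternating arms to distance $\rho/5$ in the colouring $\eta^{\psi(z)}$.

We choose $M$ first, then $a$, then $\theta$. Event 1 has high probability for large $M$, by (P1) and independence.

For event 2, take $a$ from Lemma 6, applied with $\varepsilon/12$. Every edge $e$ of a piece as in event 2 satisfies $\mathcal A(e,4\rho)$ at the level $t_0=\pm h$ of that piece. We bound the probability that this happens while $e$ is not strong.

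Move the level inside $B(e,2\rho)$ from $t_0$ to $-t_0$, keeping the level $t_0$ outside. If $\mathcal A(e,4\rho)$ still holds at the end, then $e$ is strong. Otherwise some vertex $z\in B(e,2\rho)$ with $|\psi(z)|<h$ is pivotal for $\mathcal A(e,4\rho)$ when the moving level equals $\psi(z)$.

Put $d=|z-e|$. Pivotality gives four alternating arms from $z$ to distance $d/3$. It also gives two arms from $e$ to distance $d/3$, and two arms from distance $3d/2$ to distance $4\rho$. These three regions are disjoint. Given $\psi(z)$, the other colours have an $n$-critical law. Also $\mathbb P(|\psi(z)|<h)=1/(n^2\pi_4(n))$. By (P2) and (2.1), the probability in question is at most
$$\frac{C\pi_2(\rho)}{n^2\pi_4(n)}\sum_{d\le2\rho}d\,\pi_4(d)\le C\theta^c\pi_2(r).$$
So the expected number of such edges in $B(y,2Mr)$ is at most $CM^2\theta^c\ell_r$. For small $\theta$, Markov's inequality and Lemma 6 give event 2.

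The same conditioning on $\psi(z)$ shows that event 3 fails with probability at most $CM^2r^2\pi_4(r)/(n^2\pi_4(n))\le CM^2\theta^c$.

Now assume that all three events occur. Suppose that a path $\Gamma\subset\{|\psi|<h\}\cap B(y,5r)$ of diameter at least $4r$ uses fewer than $a\ell_r/2$ strong gates. *Mark* every strong edge whose gate $\Gamma$ does not use. By event 2, every piece of level $\pm h$ interface in $B(y,2Mr)$ of diameter at least $r$ contains a marked edge.

*Claim.* Let $e$ be a marked edge in $B(y,(M+2)r)$. The next marked edge downstream of $e$ is the same at levels $h$ and $-h$.

Decrease $t$ from $h$ to $-h$. The colouring $\eta^t$ changes one vertex $z$ at a time. Cut the interfaces at $z$. The resulting strands do not depend on the colour of $z$. Call a strand *short* if it leaves $z$ and returns to $z$ within $B(z,\rho/4)$.

A short strand contains no strong edge. Indeed, the two clusters that make an edge strong keep their colours for all $t\in[-h,h]$ and do not contain $z$. The strand, closed up at $z$, would separate them, and so would enclose one of them. They are too large for this.

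Short strands pair outgoing edges at $z$ with incoming edges. If two outgoing edges were left unpaired, then so would two incoming edges be. Four disjoint interfaces would then join $z$ to distance $\rho/4$, contrary to event 3. So at most one incoming and one outgoing strand are not short.

An interface that comes from a marked edge and reaches $z$ must arrive along this incoming strand. It then follows some short strands and departs along this outgoing strand, whatever the colour of $z$. So the change at $z$ does not alter the next marked edge.

Finally, the level $-h$ interface from $e$ reaches its next marked edge within distance $r+C$, where it agrees with the interface of $\eta^{-h}$. This proves the claim.

The compact set $\Gamma$ misses a transversal of each marked gate, so it misses a thin closed strip of transversals. Remove these strips from $\{|\psi|<h\}$, and let $\mathcal C$ be the component of the remainder that contains $\Gamma$. The boundary of $\mathcal C$ consists of disjoint piecewise smooth curves, each with $\mathcal C$ on exactly one side.

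Consider a boundary curve $J$ that meets $B(y,Mr)$. By the claim, there are two possibilities. Either $J$ is a closed level curve with no marked edge, or $J$ consists of two transversals and the two level $\pm h$ arcs joining consecutive marked gates. In both cases $J$ is a Jordan curve of diameter at most $2r+C\le3r$. Since $\mathcal C$ has diameter at least $4r$, it lies outside $J$, and it contains an outer collar of $J$.

Let $P$ be the component from event 1. Draw a segment in $B(y,Mr)$ from $\Gamma$ to $P$. Its last point in $\overline{\mathcal C}$ lies on such a curve $J$. The rest of the segment avoids $J$ and its outer collar, so it lies inside $J$. Since $P$ is connected and does not meet $J$, all of $P$ lies inside $J$. This contradicts $\operatorname{diam}P>3r$.

Since $\ell_r\ge\theta^2\ell_n$, the lemma holds with $a'=a\theta^2/2$. ∎

Call $y\in r\mathbb Z^2$ *bad* if the event in Lemma 7 fails at $y$. This depends only on the $\omega_z$ with $z\in B(y,6r)$. The range of dependence, in units of $r$, is thus an absolute constant. Fix $\varepsilon$ so small that, by the Peierls argument, the $*$-connected sets of bad points have exponentially decaying diameter. This fixes $\theta$, $a'$, and a lower threshold $n_*\ge2$ for $n$.

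A *scale* is a triple $(n,h,\ell)$ of one of two kinds:

- $(n,h_n,\ell_n)$ with $n\ge n_*$ and $\delta>0$, with strong gates as above;
- $(1,h,1)$ with $h>0$ and $4\delta\le h\le h_0$, with every gate declared strong.

**Proposition 8.** *For every scale, every $x$, every integer $K\ge100$ and every $p$, the ball $B(x,Kn)$ is $K^6$-good with probability at least $1-C_pK^{-p}$. This event depends only on the $\omega_z$ with $z\in B(x,5Kn)$.*

**Proof.** Conditions (G1) and (G2) are local. On (G1), the components and curves in (G3) and (G4) lie in $B(x,3Kn)$. This gives the second assertion. For the first we may take $K$ large.

For a scale of the second kind, each component of $\{|\psi|>h/2\}$ corresponds to one cell. A path of diameter at least $10$ in $\{|\psi|<h\}$ must pass through a gate. There are $O(K^2)$ relevant edges. So the ball is always good.

Now take a scale of the first kind.

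(G1) fails with probability at most $CK^2e^{-cK}$, by (P3).

Suppose $K^{-6}\le a'$ and a path violates (G2). Then all points of $r\mathbb Z^2$ within distance $r$ of the path are bad. This has probability at most $CK^2e^{-cK}$.

For (G3), count the black clusters at level $h$ that meet $B(x,3Kn)$ and have diameter at least $\rho$. Each crosses one of $O(K^2)$ fixed annuli of size comparable to $\rho$. By (P1), their number has $L^p$ norm at most $C_pK^2$. So it exceeds $K^3$ with probability at most $C_pK^{-p}$. The same holds for the white clusters at level $-h$. Outside these events there are at most $K^6$ types.

For (G4), assume (G1). Every curve in $W_t$ encloses one of the two components forming the type of a strong gate. So it has diameter at least $\rho-C$, and all its edges $e$ satisfy $\mathcal A(e,\rho/3)$ at level $t$. By Lemma 5 and Minkowski's inequality, the integral in (G4), restricted to (G1), has $L^p$ norm at most $C_pK^2h\ell_n$. Markov's inequality completes the proof. ∎

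Given a scale, let $K_x$ be the least integer $K\ge100$ such that $B(x,Kn)$ is $K^6$-good. By Proposition 8,
$$\mathbb P(K_x\ge K)\le C_pK^{-p}\qquad\text{for every }p.\tag{4.1}$$

## 5. The effective diffusivity

**Proof of Theorem 2.** We first match a scale $(n,h,\ell)$ to $A$.

If $n_A\ge n_*$, take $(n_A,h_{n_A},\ell_{n_A})$. Note that $\delta^2\ell_k/h_k^2=k^6\pi_2(k)\pi_4(k)^2$, and that consecutive values of this sequence are comparable. So $Ah^2\asymp\ell$.

If $n_A<n_*$, then $\delta^2A\le C$. Take $(1,h,1)$ with $h=\max(4\delta,h_0A^{-1/2})$. Again $Ah^2\asymp\ell$.

In both cases
$$q=\ell/h\asymp Ah\asymp(A\ell_{n_A})^{1/2},$$
so all of Proposition 4 applies. We show that $\sigma=\sigma(A)$ is comparable to $q$.

Let $u$ be the solution with stationary gradient of mean $\xi$, and let $v$ be its conjugate. Testing the corrector equation with $\nabla u-\xi$ gives
$$\xi\cdot\langle\nabla u+A\psi\nabla^\perp u\rangle=\langle|\nabla u|^2\rangle=\sigma.$$
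By (3.1), the flux $\nabla u+A\psi\nabla^\perp u$ equals $\nabla^\perp v$. Hence $|\langle\nabla v\rangle|\ge\sigma$.

For every period vector $y$ we have $\mathbb E[u(y)-u(0)]=\xi\cdot y$ and $\mathbb E[v(y)-v(0)]=\langle\nabla v\rangle\cdot y$. Choosing suitable $y\in B(0,25n)$ gives
$$\mathbb E\operatorname*{osc}_{B(0,25n)}u\ge n,\qquad \mathbb E\operatorname*{osc}_{B(0,25n)}v\ge n\sigma.$$

Apply (3.3) in $B(0,K_0n)$, take expectations, and split according to the value of $K_0$. By Cauchy–Schwarz and (4.1),
$$n\big(q^{1/2}+q^{-1/2}\sigma\big)\le C\sum_KK^{30}\,\mathbb P(K_0=K)^{1/2}\Big(\mathbb E\int_{B(0,4Kn)}|\nabla u|^2\Big)^{1/2}\le Cn\,\sigma^{1/2}.$$
The first term on the left gives $\sigma\ge cq$, and the second gives $\sigma\le Cq$. This proves the scaling relation.

For the explicit bounds, we use that at $k=n_A$,
$$\ell_k\,\big(k^2\pi_4(k)\big)^2\asymp\max(1,\delta^2A).\tag{5.1}$$
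The arguments of Schramm–Steif and Garban give $\pi_4(k)\le Ck^{-1}\pi_2(k)^{1/2}$; see [BN, §§4–5]. With (5.1) this yields $\ell_{n_A}\ge c\delta A^{1/2}$, and so $\sigma\ge c\delta^{1/2}A^{3/4}$.

In the other direction, (P2) gives $k^2\pi_4(k)\ge ck^c\ge c\ell_k^{c/2}$. With (5.1) this yields $\ell_{n_A}^{1+c}\le CA$, which gives the upper bound. ∎

**Proof of Theorem 1.** On the triangular lattice, Du, Gao, Li and Zhuang [DGLZ, §1.1] sharpened (E) to
$$\pi_2(n)\asymp n^{-1/4},\qquad\pi_4(n)\asymp n^{-5/4}.$$
Hence $n^6\pi_2(n)\pi_4(n)^2\asymp n^{13/4}$, and $n_A\asymp\max(1,\delta^2A)^{4/13}$. By Theorem 2,
$$\sigma(A)\asymp A^{1/2}n_A^{7/8}\asymp A^{1/2}\max(1,\delta^2A)^{7/26}\asymp A^{1/2}+\delta^{7/13}A^{10/13}.\qquad∎$$

## 6. Proof of Theorem 3

Let $(n,h,\ell)$ be the scale matched to $A$ in Section 5, so that $\ell/h\asymp\sigma$. We also use the *smaller scales* $(k,h_k,\ell_k)$, for dyadic $k$ with $n_*\le k<\min(n,L)$. These satisfy $Ah_k^2\ge\ell_k$ by the definition of $n_A$, so (3.2) applies to them. By (E),
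$$\ell_k/h_k=k^{5/2+o(1)}\ge ck^2.\tag{6.1}$$
The same asymptotics show that $n\le L^{4/5+o(1)}$ when $\sigma\le L^2$.

**Step 1: a likely event.** Assume $\varepsilon\le1$ and put $Q=\lceil L^{\varepsilon/2000}\rceil$. With probability tending to $1$, uniformly in $A$, the following hold.

- For each scale in use, with first entry $k$, we have $K_z\le Q$ for all $z\in k\mathbb Z^2\cap B(0,10L)$.
- For the matched scale, $\sum_{z\in n\mathbb Z^2\cap B(x,r)}K_z^{63}\le C(r/n)^2$ whenever $B(x,r)\subset B(0,10L)$ and $r\ge Q^{100}n$.

The first statement follows from (4.1) and a union bound. For the second, the variables $\min(K_z,Q)^{63}$ have bounded means. By Proposition 8, those in the ball split into $O(Q^2)$ classes, each consisting of at least $cQ^{198}$ independent variables. By Hoeffding's inequality, a class average exceeds its mean by $1$ with probability at most $\exp(-cQ^{72})$. It is enough to consider polynomially many balls.

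We work on this event from now on. For a scale with first entry $k$, put $B_z=B(z,4K_zk)$. For every point $y$,
$$\sum_{z\in k\mathbb Z^2}K_z^{-3}\mathbf 1_{B_z}(y)\le C\sum_{z\in k\mathbb Z^2}(1+|y-z|/k)^{-3}\le C.\tag{6.2}$$
Let $x\in D_L$ and $Q^{100}k\le r\le L$. For any set of points $z\in k\mathbb Z^2\cap B(x,5r)$, Cauchy–Schwarz and (6.2) give
$$\sum_zK_z^{30}\|\nabla u\|_{L^2(B_z)}\le C\,\frac rk\,X^{1/2}\,\|\nabla u\|_{L^2(\bigcup B_z)}.\tag{6.3}$$
Here $X=1$ for the matched scale and $X=Q^{63}$ for the smaller scales.

**Step 2: oscillation of the Green function.** Let $x\in D_L$ and $R\le2L$. Let $G$ solve $\mathcal L^*G=\delta_x$ in $B(x,R)$ with zero boundary values. Here $\mathcal L^*$ is $\mathcal L$ with $A$ replaced by $-A$.

By the maximum principle, each regular level set $\{G=\mu\}$ with $\mu>0$ is a single Jordan curve surrounding $x$. By the divergence theorem,
$$\int_{\{G=\mu\}}|\nabla G|=1.\tag{6.4}$$

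Let $Q^{100}k\le r\le R/2$, where $k$ is the first entry of a scale in use. Let $q$ be the ratio $\ell/h$ of that scale. Let $I$ be the range of $G$ on the annulus $\{r\le|y-x|\le2r\}$. We claim that
$$|I|\le CX/q.\tag{6.5}$$

Choose a smooth $\Phi$ such that $\Phi'$ is supported in the interior of $I$, $0\le\Phi'\le1$, $\Phi'=1$ on the middle half of $I$, and $\int|\Phi''|=2$. Then $u=\Phi(G)$ extends to a smooth function on the plane. By (6.4) and the coarea formula,
$$\|\nabla u\|_2^2\le|I|,\qquad\|\mathcal L^*u\|_1=\int|\Phi''(G)|\,|\nabla G|^2=2.$$

Take a regular value $\mu$ in the interior of the middle half of $I$. Its level curve meets the annulus and surrounds $x$. So it contains an arc in $B(x,4r)$ of diameter at least $r$. This arc passes within distance $k$ of at least $cr/k$ points $z\in k\mathbb Z^2$, and for each of them $\Phi(\mu)\in S(u;z,K_zk)$.

Sum (3.2) over $z\in k\mathbb Z^2\cap B(x,5r)$, and use (6.2) and (6.3). We obtain
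$$\frac rk\,|I|\le C\,\frac rk\Big(\frac{X|I|}q\Big)^{1/2}+\frac{CQ^{27}}q.$$
Since $r/k\ge Q^{100}$, this proves (6.5).

**Step 3: the upper bounds.** Take $R=2L$. Then $D_L\subset B(x,R)$, so $\tau(x)\le\int G$. Put $r_j=2^{-j}R$, and let $J$ be the last index with $r_J\ge2n_*Q^{100}$.

For $1\le j\le J$ we apply (6.5) with $r=r_j$. If $r_j\ge Q^{100}n$, we use the matched scale. Otherwise we use the smaller scale with $r_j/2<Q^{100}k\le r_j$. By (6.1), the oscillation of $G$ on the $j$th annulus is at most $C/\sigma+CQ^{263}/r_j^2$. Summing inward from the boundary gives
$$m_j:=\max_{|y-x|\ge r_j}G\le\frac{Cj}\sigma+\frac{CQ^{263}}{r_j^2}.$$

Near the pole, let $V(\mu)=|\{G>\mu\}|$. The isoperimetric inequality, Cauchy–Schwarz and (6.4) give $-V'\ge4\pi V$ almost everywhere. Hence $\int(G-m_J)_+\le V(m_J)/(4\pi)\le r_J^2/4$. Altogether,
$$\tau(x)\le C\sum_{j\le J}r_j^2m_j+r_J^2\le\frac{CL^2}\sigma+CQ^{263}\log L\le\frac{CL^2}\sigma+L^\varepsilon$$
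for large $L$.

Let $\phi>0$ be the principal eigenfunction of $\mathcal L^*$ in $D_L$. Then $\int\phi=\lambda\int\tau\phi$, so $1/\lambda\le\max\tau$.

**Step 4: the lower bound.** For every nonzero $w\in H^1_0(D_L)$ with $b\cdot\nabla w=0$, one has $\lambda\le\int|\nabla w|^2/\int w^2$; see [BHN] or [IKNR, §2.1]. Take $w$ to be a fixed function of $\psi_0$ supported near the centre of one cell. This gives $\lambda\le C$.

It remains to show that $\lambda\le C\sigma/L^2$ when $\sigma\le L^2$. In that case $Q^{100}n\le L^{0.9}$ for large $L$.

Take $R=L/5$, $x\in B(0,L/5)$, and $L^{0.9}\le r\le R/4$. The local conjugates $v$ of $G$, defined by (3.1) with $-A$ in place of $A$, have period $\pm1$ around $x$. This follows by integrating (3.1) along a level curve of $G$ and using (6.4).

Divide a circle of radius $s\in[2r,3r]$ around $x$ into arcs of length between $n$ and $2n$. Adding the increments of $v$ along these arcs gives
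$$1\le C\sum_z\operatorname*{osc}_{B(z,25n)}v,$$
where $z$ runs over the points of $n\mathbb Z^2$ within distance $n$ of the circle. The corresponding balls $B_z$ lie in $\{r<|y-x|<4r\}$. Average over $s$ and apply (3.3) and (6.3). The result is
$$\int_{r<|y-x|<4r}|\nabla G|^2\ge\frac c\sigma.$$

Sum this over $r=R/4,\dots,R/4^j$, for a fixed $j$. By (6.4), the energy of $G$ outside a ball is at most the maximum of $G$ there, and this maximum is attained on the boundary of the ball. So the maximum of $G$ on $\partial B(x,4^{-j}R)$ is at least $cj/\sigma$. By (6.5), its minimum on that circle is at least $(cj-C)/\sigma$.

Fix $j$ with $cj-C\ge1$. By the maximum principle, $G\ge1/\sigma$ on $B(x,4^{-j}R)$.

Let $B=B(0,L/5)$, and let $w$ solve $\mathcal Lw=\mathbf 1_B$ in $D_L$ with zero boundary values. For $x\in B$ we have $B(x,R)\subset D_L$, so $w(x)\ge\int_BG\ge cL^2/\sigma$. Therefore
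$$\int_B\phi=\lambda\int_{D_L}w\phi\ge\lambda\,\frac{cL^2}\sigma\int_B\phi.$$
This gives $\lambda\le C\sigma/L^2$ and completes the proof. ∎
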